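\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\eps{\epsilon}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\C{\mathbb{C}}

\title{A quadratic Bogolyubov theorem with polylogarithmic bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bogolyubov's lemma tells us that if $A\subset\F_p^n$ has density $\alpha$,
then there is an affine subspace of codimension polynomial in $1/\alpha$,
every point of which is the fourth vertex of a parallelogram whose other
vertices lie in $A$. A well-known theorem of Sanders reduces the
codimension to a power of $\log(1/\alpha)$.

Castro-Silva, Golovnev, Gur and Wolf \cite{CGGW} have recently found a
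quadratic version of the lemma for $\F_2^n$. It provides a variety, defined
by a number of quadratic equations that is polynomial in $1/\alpha$, every
point of which is the eighth vertex of a cube whose other vertices lie in
$A$. We show that a power of $\log(1/\alpha)$ equations is enough, for every
prime $p$. This is the quadratic analogue of Sanders's theorem, and it is
best possible apart from the value of the exponent. We also show that every
point of the variety is completed to a cube in almost as many ways as it
would be by a random subset of the variety of density $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, and suppose that we know the values of an affine function
$\ell$ only on a set $A\subset\F_p^n$ of density $\alpha$. If $w+h$, $w+k$
and $w+h+k$ all belong to $A$, then we also know $\ell(w)$, since it equals
$\ell(w+h)+\ell(w+k)-\ell(w+h+k)$. Bogolyubov's argument shows that this
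happens for a highly structured set of $w$. Indeed, identifying sets with
their characteristic functions and writing $\omega=\exp(2\pi i/p)$, we have
\[\E_{h,k}A(w+h)A(w+k)A(w+h+k)=\sum_\xi|\hat A(\xi)|^2\hat A(\xi)\omega^{\xi(w)}.\]
This function of $w$ has mean $\alpha^3$. Up to a small uniform error it
depends only on the values of $\xi(w)$ for the few $\xi$ at which $\hat A$ is
large, so it is positive throughout an affine subspace of codimension
$\alpha^{-O(1)}$.

This bound is far from the truth. Using the almost-periodicity method of
Croot and Sisask \cite{CS}, Sanders \cite{San} showed that the codimension
can be taken to be polylogarithmic in $1/\alpha$. (See also \cite{SS} for
sums of three sets, and \cite{Fei,HKL} for recent improvements.) It is this
form of the lemma that lies behind his quasipolynomial bounds for Freiman's
theorem.

Now let us replace $\ell$ by a quadratic polynomial $q$. Parallelograms are
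no longer of any use, but cubes are, because
\begin{equation}\label{cube}
q(w)=\sum_{\emptyset\ne S\subset\{1,2,3\}}(-1)^{|S|+1}
q\Bigl(w+\sum_{i\in S}h_i\Bigr).
\end{equation}
This time we cannot hope to recover $q$ on a large subspace. If $A$ is the
zero set of $q$ and the seven points on the right lie in $A$, then so does
$w$, and $A$ need not contain any affine subspace of small codimension. We
must therefore allow quadratic equations.

\begin{definition}
A \emph{quadratic variety of complexity at most $m$} is the set of common
zeros of at most $m$ polynomials of degree at most $2$. For a set $A$ and a
point $w$, write
\[\Lambda_w(A)=\E_{h_1,h_2,h_3}\prod_{\emptyset\ne S\subset\{1,2,3\}}
A\Bigl(w+\sum_{i\in S}h_i\Bigr).\]
We say that $A$ \emph{completes} $w$ if $\Lambda_w(A)>0$.
\end{definition}

Castro-Silva, Golovnev, Gur and Wolf \cite[Theorems 1.1 and 4.2]{CGGW}
proved that if $A\subset\F_2^n$ has density $\alpha$, then there is a
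non-empty quadratic variety $W$ of complexity $\alpha^{-O(1)}$ such that
$\Lambda_w(A)\geq\exp(-\alpha^{-O(1)})$ for every $w\in W$. They used this to
obtain worst-case to average-case reductions for quadratic problems. As they
report, a similar theorem was found independently by Peluse, as a component
of a proof of the inverse theorem for the $U^4$-norm.

Thus, the quadratic theory has reached the point where the linear theory
stood before Sanders, and one would like to know whether his theorem has a
quadratic counterpart as well. Our main result, Theorem \ref{main}, is that it
does. For every prime $p$ and every $\eps>0$, the variety $W$ can be taken to
have complexity at most $(\log_2(4/\alpha))^{C}$, where $C=C(p,\eps)$, and to
satisfy
\[\Lambda_w(A\cap W)\geq(1-\eps)\alpha^7\Lambda_w(W)\quad\text{for every }w\in W.\]
A polylogarithmic bound of a related kind is known for the bilinear Bogolyubov
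theorem, by work of Hosseini and Lovett \cite{HL}. There one takes several
successive sumsets, whereas here we have just the seven points of (\ref{cube})
at our disposal.

Since the inverse theorem for the $U^3$-norm is now known with polynomial
bounds \cite{GGMT1,GGMT2}, it may not be obvious where the difficulty lies.
In fact there are two difficulties. The first is that if $A$ fails to
complete some point, then the inverse theorem increases the density by only
$\alpha^{O(1)}$, so it has to be applied $\alpha^{-O(1)}$ times. We need to
multiply the density by a constant greater than $1$. In the linear setting
this is what the method of Kelley and Meka \cite{KM} achieves. We shall apply
their theorem to the sets $A\cap(A-h)$, and use the inverse theorem merely to
draw up a list of the frequencies that can occur. The length of the list will
enter our bounds only through its logarithm.

The second difficulty appears when we iterate. After a few steps our set lives
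inside a variety defined by $R$ quadratic equations, so its density in the
ambient space is about $\alpha p^{-R}$. If each step were to add $R^{O(1)}$
further quadratic equations, then the final bound would be useless. In
\cite{CGGW} the corresponding problem is dealt with by means of Prendiville's
relative inverse theorem \cite{Pre}. We shall instead prove a relative form of
the theorem of Kelley and Meka. It turns out that this is the only place where
we must avoid a dependence on $R$: all our other losses can be paid for with
\emph{linear} equations, and these cause no trouble later on, since a subspace
is just another vector space.

\section{Quadratic varieties and rank}

Throughout the paper $p$ is fixed, and all constants are allowed to depend on
it. The letter $V$ denotes a finite-dimensional vector space over $\F_p$, and
we apply statements about $V$ to affine spaces by choosing an origin.
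The letter $L$ always denotes an integer that is at least $2$, so that
constant factors can be absorbed into powers of $L$, and exponents called $C$
are positive integers.

For $\xi\in V^*$ we set $\hat f(\xi)=\E_xf(x)\omega^{-\xi(x)}$. If $\Gamma$ is a
subspace of $V^*$ with annihilator $\Gamma^\perp$, then
\begin{equation}\label{poisson}
\E_{x\in x_0+\Gamma^\perp}f(x)=\sum_{\xi\in\Gamma}\hat f(\xi)\omega^{\xi(x_0)}.
\end{equation}
The uniformity norms of \cite{Gow} that we need are given by
\[\|f\|_{U^2}^4=\E_{x,u,v}f(x)\overline{f(x+u)}\,\overline{f(x+v)}f(x+u+v)
=\sum_\xi|\hat f(\xi)|^4\]
and $\|f\|_{U^3}^8=\E_h\|f\,\overline{f(\cdot+h)}\|_{U^2}^4$.

A \emph{quadratic map} $Q:V\to\F_p^R$ is a map whose coordinates are
polynomials of degree at most $2$. Associated with it is the symmetric
bilinear map
\[B_Q(x,y)=Q(x+y)-Q(x)-Q(y)+Q(0).\]
The \emph{rank} of $Q$ is the least rank of any of the bilinear forms
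$\lambda\cdot B_Q$ with $\lambda\ne0$. (It is infinite if $R=0$.) Restricting
to an affine subspace of codimension $j$ reduces the rank by at most $2j$.

If $q$ is a single quadratic polynomial of rank $\rho$, then squaring shows
that $|\E_x\omega^{q(x)}|\leq p^{-\rho/2}$. On expanding in characters, we
deduce that if $Q$ has rank at least $\rho$ and $\ell:V\to\F_p^j$ is a linear
surjection, then
\begin{equation}\label{atoms}
\bigl|\P(Q(x)=a,\ \ell(x)=b)-p^{-R-j}\bigr|\leq p^{-\rho/2}
\end{equation}
for all $a$ and $b$. High rank can always be obtained at the price of some
linear equations, by the rank-reduction argument of Green and Tao \cite{GT2}.

\begin{lemma}\label{reduce}
Let $W\subset V$ be defined by $R$ quadratic equations and let $\rho$ be a
positive integer. Then $W$ can be partitioned into sets, each of which is the
zero set, in some affine subspace of codimension at most $R\rho$, of a
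quadratic map with at most $R$ coordinates and with rank at least $\rho$ on
that subspace.
\end{lemma}

\begin{proof}
If some non-trivial combination $q$ of the equations has rank less than
$\rho$, then we may take $q=0$ to be one of the equations. On each coset of
the radical of $B_q$ the function $q$ is affine, so its zero set there is
either empty or an affine subspace of codimension at most $\rho$ in $V$.
Inside such a subspace $R-1$ equations remain, and we apply induction.
\end{proof}

We shall also need to know that the values of $Q$ and $B_Q$ at several random
points are almost independent. The next lemma and its proof are a variant of
the equidistribution lemma of Gowers and Wolf for square-independent linear
forms \cite[Section 3.3]{GW1}.

\begin{lemma}\label{indep}
Let $Q:V\to\F_p^R$ have rank at least $\rho$ on a subspace $T$, and let
$x_1,\dots,x_n$ be independent, each of them uniform on either $V$ or $T$.
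Fix constants $a_i\in\F_p^R$ and affine maps $a_{ij}:V^2\to\F_p^R$. For
$I\subset\{1,\dots,n\}$ let $\mathcal E_I$ be the event that
\[Q(x_i)=a_i\quad(i\in I),\qquad
B_Q(x_i,x_j)=a_{ij}(x_i,x_j)\quad(i,j\in I,\ i<j),\]
and let $\mathcal E=\mathcal E_{\{1,\dots,n\}}$. If
$\tau=p^{Rn^2-\rho/2}$ is at most $1/2$, then the following statements hold.

(i) The ratio of $\P(\mathcal E_I)$ to $p^{-R|I|(|I|+1)/2}$ is within $\tau$
of $1$.

(ii) If $F$ depends only on $(x_i)_{i\in I}$ and $|F|\leq1$, then
$|\E(F|\mathcal E)-\E(F|\mathcal E_I)|\leq3\tau$.

(iii) If $\ell$ is a non-zero linear form in $(x_1,\dots,x_n)$, then
$|\E(\omega^\ell|\mathcal E)|\leq2\tau$.
\end{lemma}

\begin{proof}
Let $\nu_I$ be the characteristic function of $\mathcal E_I$ multiplied by
$p^{R|I|(|I|+1)/2}$, and let $\nu=\nu_{\{1,\dots,n\}}$. Then $\nu_I$ is the
sum of $\omega^P$ over all linear combinations $P$ of the equations that
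define $\mathcal E_I$. Hence $\nu-\nu_I$ is a sum of at most $p^{Rn^2}$ terms
$\omega^P$, in each of which a non-zero coefficient is attached to an equation
involving some $x_i$ with $i\notin I$.

Take such a term, let $\ell$ be any linear form, and average
$F\omega^{P+\ell}$ over $x_i$. If the coefficient of $Q(x_i)$ is non-zero,
then the result has modulus at most $p^{-\rho/2}$. Otherwise the exponent is
affine in $x_i$, and its linear part is a fixed form plus
$\sum_{j\ne i}\lambda_j\cdot B_Q(x_j,\cdot)$, where some $\lambda_j$ is
non-zero. The average is then zero unless this linear part vanishes, which
happens with probability at most $p^{-\rho}$. Therefore
\[|\E F(\nu-\nu_I)\omega^\ell|\leq\tau.\]
Taking $I=\emptyset$ gives $|\E\nu-1|\leq\tau$, and also (iii). The same
argument applied just to the variables in $I$ gives (i). Finally,
$\E(F|\mathcal E)$ is within $\tau$ of $\E F\nu$ and $\E(F|\mathcal E_I)$ is
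within $\tau$ of $\E F\nu_I$, which proves (ii).
\end{proof}

We end this section with the quadratic version of the notion of spreadness
used by Kelley and Meka. For the reason given in the introduction, it is
important to count the two kinds of equation separately.

\begin{definition}
Let $W\subset V$ be a quadratic variety and let $A\subset W$ have density
$\alpha$ in $W$. We say that $A$ is \emph{$(c,k,M)$-spread in $W$} if
\[|A\cap Y|\leq(1+c)\alpha|W\cap Y|\]
whenever $Y$ is the set of solutions of at most $k$ quadratic equations and at
most $M$ (possibly inhomogeneous) linear equations.
\end{definition}

\section{The complexity of the variety}

\subsection{Logarithmic complexity is necessary}

Let us first see what the best possible result could be.

\begin{proposition}\label{lower}
Let $A\subset\F_p^n$ be a subspace of density $\alpha$. If $A$ completes every
point of a non-empty quadratic variety $W$ of complexity at most $m$, then
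$m\geq\frac12\log_p(1/\alpha)$.
\end{proposition}

\begin{proof}
By (\ref{cube}), applied to the linear forms that vanish on $A$, we have
$W\subset A$. Warning's second theorem \cite{War} states that a non-empty set
defined by polynomials whose degrees sum to $D$ has density at least
$p^{-D}$. Hence $p^{-2m}\leq\alpha$.
\end{proof}

\subsection{A review of almost periodicity and inverse theorems}

We shall use three substantial results without proof. The first is Sanders's
form of almost periodicity \cite{CS,San}; the statement below follows from
\cite[Theorem 3.2]{SS}.

\begin{theorem}\label{ap}
For every $\eps>0$ there exists $C$ with the following property. Let
$X,Y\subset V$ have density at least $2^{-L}$ and let $S\subset V$. Then there
is a subspace $H$ of codimension at most $L^C$ such that
\[|\P(y-x+v\in S)-\P(y-x\in S)|\leq\eps,\]
where $x$, $y$ and $v$ are chosen independently and uniformly from $X$, $Y$
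and $H$.
\end{theorem}

The second is due to Kelley and Meka \cite{KM} (see also the exposition
\cite{BS}). They show that the normalized convolution of two spread sets is
close to $1$ in a high $L_t$-norm, and the form we want follows from this by
H\"older's inequality.

\begin{theorem}\label{km}
For every $\eps>0$ there exist $\delta\in(0,1/2)$ and $C$ with the following
property. Let $\alpha\geq2^{-L}$. Suppose that each of $A_1,A_2,A_3\subset V$
has density at least $(1-\delta)\alpha$, and has density at most
$(1+\delta)\alpha$ on every affine subspace of codimension at most $L^C$. Then
\[\E_{x,y}A_1(x)A_2(y)A_3(x+y)\geq(1-\eps)\alpha^3.\]
\end{theorem}

The third is the inverse theorem for the $U^3$-norm, due to Green and Tao
\cite{GT1} and to Samorodnitsky \cite{Sam}, with the polynomial bounds proved
by Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}.

\begin{theorem}\label{inverse}
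There exists $C$ such that if $0<\eta\leq1/2$ and $f:V\to\C$ satisfies
$\|f\|_\infty\leq1$ and $\|f\|_{U^3}\geq\eta$, then
$|\E_xf(x)\omega^{-q(x)}|\geq\eta^C$ for some polynomial $q:V\to\F_p$ of degree
at most $2$.
\end{theorem}

Now let us draw two consequences. The first is a one-sided companion of
Theorem \ref{km}, which has the advantage that it needs no lower bound on the
densities of the sets. The proof is the sifting argument of \cite{KM}.

\begin{lemma}\label{sift}
For every $c>0$ there exists $C$ with the following property. Let $t\geq2$ be
an integer, let $\beta\geq2^{-t}$, and suppose that $X,Y\subset V$ have density
at most $\beta$ on every affine subspace of codimension at most $t^C$. Then the
function $g(u)=\E_xX(x)Y(x+u)$ satisfies $\|g\|_t\leq(1+c)\beta^2$.
\end{lemma}

\begin{proof}
Choose $\eps>0$ with $(1-3\eps)^{-1}=1+c$. By increasing $t$ if necessary, we
may assume that $(1-\eps)^t\leq\eps/2$. Let $\sigma=\|g\|_t$, which we may
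assume is at least $\beta^2$, and let $S=\{u:g(u)>(1-\eps)\sigma\}$. For
$\mathbf s\in V^t$ let $X_{\mathbf s}=\bigcap_i(X-s_i)$ and
$Y_{\mathbf s}=\bigcap_i(Y-s_i)$. If $F$ is the function $1-\eps^{-1}(1-S)$,
then
\[\E_{\mathbf s}\E_{x,y}X_{\mathbf s}(x)Y_{\mathbf s}(y)F(y-x)
=\E_ug(u)^tF(u)\geq\sigma^t/2.\]
Fix $\mathbf s$ for which the inner expectation is at least $\sigma^t/2$. Then
$X_{\mathbf s}$ and $Y_{\mathbf s}$ have density at least $2^{-2t^2-1}$, and
$y-x\in S$ for a proportion at least $1-\eps$ of the pairs in
$X_{\mathbf s}\times Y_{\mathbf s}$. By Theorem \ref{ap} there is a subspace
$H$ of codimension $t^{O_c(1)}$ with a coset on which $S$ has density at least
$1-2\eps$. The average of $g$ over this coset is at least $(1-3\eps)\sigma$.
But it is at most $\beta^2$, since $X$ has density at most $\beta$ and $Y$ has
density at most $\beta$ on every coset of $H$.
\end{proof}

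The second consequence concerns the sets
\[A_h=A\cap(A-h).\]
It tells us that their large Fourier coefficients can be predicted from a list
that does not depend on $h$. The first half of the proof is the Hahn-Banach
decomposition of Gowers and Wolf \cite{GW2}.

\begin{lemma}\label{list}
Let $A\subset V$ and let $0<\eta\leq1/2$. There is a non-empty list of at most
$\eta^{-O(1)}$ pairs $(q,\gamma)$, where $q$ is a quadratic polynomial and
$\gamma\in V^*$, with the following property. For all but a proportion $\eta$
of $h\in V$, every $\xi$ with $|\widehat{A_h}(\xi)|\geq\eta$ is equal to
$B_q(h,\cdot)+\gamma$ for some pair in the list.
\end{lemma}

\begin{proof}
Let $\theta=\eta^2/10$ and $M=\theta^{-2C}$, with $C$ as in Theorem
\ref{inverse}. We claim that $A=\sum_qc_q\omega^q+g+b$, where the sum is over
quadratic polynomials, $\sum|c_q|\leq M$, $\|g\|_{U^3}\leq\theta$ and
$\|b\|_1\leq\theta$. If not, then the Hahn-Banach theorem gives us a function
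$\psi$ with $|\langle A,\psi\rangle|>1$ and
\[M\max_q|\langle\psi,\omega^q\rangle|+\theta\|\psi\|_{U^3}^*
+\theta\|\psi\|_\infty\leq1,\]
where $\|\cdot\|_{U^3}^*$ is the dual norm. Since
$1<\|\psi\|_2^2\leq\|\psi\|_{U^3}\|\psi\|_{U^3}^*$, the function $\theta\psi$ is
bounded by $1$ and has $U^3$-norm at least $\theta^2$. Theorem \ref{inverse}
then gives $q$ with $|\langle\psi,\omega^q\rangle|>1/M$, which is a
contradiction.

Now sample $J=\lceil M^2/\theta^2\rceil$ terms of the sum independently, with
probabilities proportional to $|c_q|$. Suitably rescaled, the sample
approximates the sum with mean square error at most $M^2/J$. Thus, at the cost
of allowing $\|b\|_1\leq2\theta$, we may assume that the sum has at most $J$
terms and that each $|c_q|$ is at most $1$.

Substitute this decomposition for the second factor in $A_h(x)=A(x)A(x+h)$.
The contribution of $b$ to any Fourier coefficient is at most $\eta/3$. By the
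Gowers-Cauchy-Schwarz inequality \cite{Gow},
\[\E_h\|A\,g(\cdot+h)\|_{U^2}^4\leq\|A\|_{U^3}^4\|g\|_{U^3}^4\leq\theta^4,\]
so for all but a proportion $81\theta^4/\eta^4\leq\eta$ of $h$, the
contribution of $g$ to every Fourier coefficient is at most $\eta/3$ as well.
For such $h$, if $|\widehat{A_h}(\xi)|\geq\eta$, then
$|\E_xA(x)\omega^{q(x+h)-\xi(x)}|\geq\eta/3J$ for one of our polynomials $q$.
As $q(x+h)-q(x)-B_q(h,x)$ does not depend on $x$, this says that $A\omega^q$
has a Fourier coefficient of modulus at least $\eta/3J$ at
$\gamma=\xi-B_q(h,\cdot)$. By Parseval's identity there are at most
$(3J/\eta)^2$ such $\gamma$ for each $q$.
\end{proof}

\subsection{Counting parallelograms inside a variety}

Our next aim is a version of Theorem \ref{km} for subsets of a variety $W$ of
high rank. The idea is to choose three parallel affine subspaces at random
inside $W$. On these our set is dense, so Theorem \ref{km} can be applied
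provided that spreadness has survived the restriction.

Given a quadratic map $Q:V\to\F_p^R$ and a point $w$, let
\[T_w=\{u\in V:Q(w+u)=Q(w-u)\}.\]
This is a subspace of codimension at most $R$, and is the whole of $V$ when
$p=2$. Its relevance is that $Q(w+tu)-Q(w)=t^2(Q(w+u)-Q(w))$ whenever
$u\in T_w$ and $t\in\F_p$.

\begin{proposition}\label{relkm}
For every $\eps\in(0,1)$ there exist $\delta\in(0,1)$ and $C$ with the
following property. Let $Q:V\to\F_p^R$ have rank at least $(L+R)^C$, let
$A$ be a subset of $W=Q^{-1}(0)$, let $w\in V$ and let
$2^{-L}\leq\alpha\leq1$. Suppose that

(i) $A$ has density at least $(1-\delta)\alpha p^{-R}$ in $V$;

(ii) $A$ has density at most $(1+\delta)\alpha p^{-R}$ on every affine subspace
that has codimension at most $L^C$ in a coset of $T_w$.

\noindent Then
\[\E_{x,y}A(w+x)A(w+y)A(w+x+y)\geq(1-\eps)\alpha^3p^{-3R}.\]
\end{proposition}

\begin{proof}
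We may assume that $w=0$. Write $T=T_0$ and $B=B_Q$. Let $\delta_0$ and $C_0$
be given by Theorem \ref{km} for $\eps/2$, and set $k=L^{C_0}$,
$\delta=\eps\delta_0/100$ and $N=L+R$. We shall use the parameters
\[\eta=2^{-N^{C_1}},\qquad m=N^{C_2},\qquad\rho=N^C,\]
where $C_1$, $C_2$ and $C$ are chosen in that order, each sufficiently large
in terms of $\eps$ and the earlier constants. Since $Q$ has rank at least
$\rho-2R$ on $T$, Lemma \ref{indep} applies to up to $m+2$ variables with an
error $\tau\leq p^{R(m+2)^2+R-\rho/2}$, which is negligible compared with all
the other quantities in the proof.

Choose $a\in V$ and $u_1,\dots,u_m\in T$ uniformly at random, subject to the
conditions
\begin{equation}\label{flat}
Q(a)=0,\qquad Q(u_i)=Q(0),\qquad B(a,u_i)=0,\qquad B(u_i,u_j)=0\quad(i<j).
\end{equation}
Define $\phi:\F_p^m\to T$ by $\phi(y)=\sum y_iu_i$, and call the resulting
distribution of $(a,\phi)$ $\pi$. Because the $u_i$ lie in $T$, the conditions
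say precisely that $a\in W$, that $Q$ is constant on the image of $\phi$ and
that $B(a,\cdot)$ vanishes on that image. It follows that $a+\phi(y)\in W$ for
every $y$. It also follows that $\pi$ is unchanged if we compose $\phi$ with an
invertible linear map or replace $a$ by $a+\phi(y)$. Let
\[A_{a,\phi}=\{y\in\F_p^m:a+\phi(y)\in A\}.\]
We claim that, with probability at least $1-\delta\alpha$, this set has density
at most $(1+2\delta)\alpha$ on every affine subspace of codimension at most $k$.

To prove the claim, let $S=\{\xi:|\hat A(\xi)|\geq\eta\}$ and write $A=FW+g$,
where
\[F=p^R\sum_{\xi\in S}\hat A(\xi)\omega^\xi.\]
Parseval's identity gives $|S|\leq\eta^{-2}$, $\|F\|_2\leq p^R$ and
$\sum|\hat F|\leq p^R/\eta$. Thus $g$ is supported on $W$, with
$\|g\|_2\leq2p^R$ and $\|g\|_\infty\leq2p^R/\eta$. Every Fourier coefficient of
$W-p^{-R}$ has modulus at most $p^{-\rho/2}$, so
$\|\hat g\|_\infty\leq\eta+p^{R-\rho/2}/\eta\leq2\eta$.

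Let us deal with $g$ first. Write $g_{a,\phi}(y)=g(a+\phi(y))$ and
\[\Phi(a,u,v)=g(a)\overline{g(a+u)}\,\overline{g(a+v)}g(a+u+v).\]
Two random elements of $\F_p^m$ are linearly dependent with probability
$O(p^{-m})$. By the symmetries of $\pi$ and Lemma \ref{indep}(ii), the
expectation of $\|g_{a,\phi}\|_{U^2}^4$ is therefore within
$O((p^{-m}+\tau)\|g\|_\infty^4)$ of the expectation of $\Phi(a,u_1,u_2)$ subject
to just those conditions in (\ref{flat}) that involve $a$, $u_1$ and $u_2$
alone. If $\Phi(a,u_1,u_2)\ne0$, then all four points lie in $W$, and these
conditions are equivalent to the statement that $u_1$ and $u_2$ belong to
$K=\{u\in T:Q(u)=Q(0)\}$. By Lemma \ref{indep}(i), and because $T$ has
codimension at most $R$, the conditional expectation has modulus at most
\[2p^{8R}\bigl|\E_{a,u,v\in V}\Phi(a,u,v)K(u)K(v)\bigr|.\]
If we put $x=a$ and $y=a+v$ and apply the Cauchy-Schwarz inequality in $(x,y)$,
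then we find that this last average is at most
\[\|g\|_2^2\Bigl(\E_{x,y}\bigl|\E_uK(u)\overline{g(x+u)}g(y+u)\bigr|^2\Bigr)^{1/2}
\leq\|g\|_2^2\|g\|_{U^2}^2\leq\|g\|_2^3\|\hat g\|_\infty\leq16p^{3R}\eta.\]
Hence $\E\|g_{a,\phi}\|_{U^2}^4\leq40p^{11R}\eta$. By Markov's inequality and
our choice of $\eta$, with probability at least $1-\delta\alpha/2$ every
Fourier coefficient of $g_{a,\phi}$ has modulus at most $\delta\alpha p^{-k}/2$.
In that case (\ref{poisson}) shows that its average over any affine subspace of
codimension at most $k$ has modulus at most $\delta\alpha/2$.

Now we turn to $F$. If $\xi\notin T^\perp$, then Lemma \ref{indep}(iii) implies
that $\xi\circ\phi=0$ with probability at most $p^{-m}+2\tau$. There are at
most $(p\eta^{-2})^{k+1}$ linear combinations of at most $k+1$ elements of $S$.
So with probability at least $1-\delta\alpha/2$, every such combination that
vanishes on the image of $\phi$ belongs to $T^\perp$. Suppose that this is the
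case, and let $y_0+Z$ be an affine subspace of $\F_p^m$ of codimension at most
$k$. Let $S'$ be the set of $\xi\in S$ such that $\xi\circ\phi$ vanishes on $Z$.
Choose $\xi_1,\dots,\xi_j\in S'$, with $j\leq k$, such that the forms
$\xi_i\circ\phi$ span all the forms $\xi\circ\phi$ with $\xi\in S'$, and let
$\Gamma$ be the span of $T^\perp$ and the $\xi_i$. Then $S'=S\cap\Gamma$. Writing
$x_0=a+\phi(y_0)$, we deduce that
\[\E_{y\in y_0+Z}F(a+\phi(y))=p^R\sum_{\xi\in S\cap\Gamma}\hat A(\xi)\omega^{\xi(x_0)}.\]
By (\ref{poisson}), this differs by at most $p^{2R+k}\eta\leq\delta\alpha/2$ from
$p^R$ times the density of $A$ on $x_0+\Gamma^\perp$, which is at most
$(1+\delta)\alpha$ by hypothesis (ii). Adding the contributions of $F$ and $g$
proves the claim.

Next we need a lower bound for the density $d$ of $A_{a,\phi}$. Its expectation
is the probability that $a\in A$, which is at least $(1-2\delta)\alpha$ by
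hypothesis (i) and Lemma \ref{indep}. By the claim, the positive part of
$(1+2\delta)\alpha-d$ has expectation at most $5\delta\alpha$, so
$d<(1-\delta_0)\alpha$ with probability at most $5\delta/\delta_0$. Thus
$A_{a,\phi}$ satisfies the hypotheses of Theorem \ref{km} with probability at
least $1-6\delta/\delta_0$.

Finally, choose $a,b\in V$ and $u_1,\dots,u_m\in T$ at random, subject to
(\ref{flat}) for both $a$ and $b$, and to the further condition $B(a,b)=Q(0)$,
which says that $a+b\in W$. By Lemma \ref{indep}(ii), any event concerning
$(a,\phi)$ or $(b,\phi)$ has probability within $3\tau$ of its probability under
$\pi$. The same is true of $(a+b,\phi)$. Indeed, in terms of $a$ and $a'=a+b$
our conditions are (\ref{flat}) for both $a$ and $a'$, together with
$B(a,a')=Q(-a)-Q(a)-Q(0)$, and the right-hand side here is affine in $a$. So with
probability at least $1-\eps/4$ we may apply Theorem \ref{km} to $A_{a,\phi}$,
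$A_{b,\phi}$ and $A_{a+b,\phi}$, and therefore
\[\E\,\E_{y,z}A(a+\phi(y))A(b+\phi(z))A(a+b+\phi(y+z))\geq(1-3\eps/4)\alpha^3.\]
Since $(a+\phi(y),b+\phi(z))$ has the same distribution as $(a,b)$, the left-hand
side is the probability that $a$, $b$ and $a+b$ all lie in $A$. By Lemma
\ref{indep} once more, this differs by $O(\tau)$ from
$p^{3R}\E_{x,y\in V}A(x)A(y)A(x+y)$, and the result follows.
\end{proof}

\subsection{Polylogarithmic complexity is sufficient}

The connection between cubes and parallelograms is the identity
\begin{equation}\label{slice}
\Lambda_w(A)=\E_hA(w+h)\,\E_{x,y}A_h(w+x)A_h(w+y)A_h(w+x+y).
\end{equation}
Suppose that $A$ has density $\alpha$ in $W=Q^{-1}(0)$. Then $A_h$ is contained in
\[X_h=\{x:Q(x+h)=Q(x)\}.\]
For a typical $h$ this is a coset of the subspace $h^\perp=\ker B_Q(h,\cdot)$, of
codimension $R$, and we expect $A_h$ to have density $\alpha^2p^{-R}$ in it. We
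would like to apply Proposition \ref{relkm} inside $X_h$, so we must rule out
density increments for $A_h$. By Lemma \ref{list}, we need only worry about
subspaces that vary with $h$ in a bilinear way. The next lemma deals with one
such family. The point of the proof is that, once we lift $A$ to the graph of a
suitable quadratic map, the densities in question become the values of a
convolution.

\begin{lemma}\label{cells}
For every $\delta>0$ there exist $c>0$ and $C$ with the following property. Let
$s\geq L+R+k$ be an integer, let $Q:V\to\F_p^R$ have rank at least $s^C$, and let
$A$ be a $(c,k,s^C)$-spread subset of $W=Q^{-1}(0)$ of density $\alpha\geq2^{-L}$
in $W$. Let $q_1,\dots,q_k$ be quadratic polynomials and let $T$ be a subspace of
codimension at most $s$. Then, for all but a proportion $2^{-s}$ of $h\in V$, the
set $A_h$ has density at most $(1+\delta)\alpha^2p^{-R}$ on every coset of
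\[Z_h=T\cap h^\perp\cap\bigcap_{j=1}^k\ker B_{q_j}(h,\cdot).\]
\end{lemma}

\begin{proof}
Choose $c$ with $(1+c)^6\leq1+\delta$, and then an integer $t=O_\delta(s)$ with
$2^{-t}\leq p^{-s}$ and $p^{2s}(1+c)^{-t}\leq2^{-s-1}$. Let $K=s^{O_\delta(1)}$ be
the codimension that Lemma \ref{sift} requires for these $c$ and $t$. Choose an
integer $\rho=s^{O_\delta(1)}$ so large that $p^{-\rho/2}\leq cp^{-s-K}$ and
$p^{s-\rho}\leq2^{-s-1}$, and let $\rho_1=\rho+4s$.

We begin by removing any low-rank relations. Start with the whole of $V$. If some
non-trivial combination of the coordinates of $Q$ and the remaining $q_j$ has rank
less than $\rho_1$ on the current subspace, then pass to its radical and discard
one of the $q_j$ that it involves. There always is such a $q_j$, provided that $Q$
has rank at least $(2k+1)\rho_1$ on $V$. We end up with a subspace $V'$ of
codimension at most $k\rho_1$ and a map $q':V\to\F_p^r$, consisting of the
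surviving $q_j$, such that $P=(Q,q')$ has rank at least $\rho_1$ on $V'$. For each
$j$ we have
\[B_{q_j}=\lambda_j\cdot B_P+E_j,\]
where $\lambda_j\in\F_p^{R+r}$ and $E_j$ is a bilinear form that vanishes on
$V'\times V'$. Let
\[H_h=V'\cap T\cap\bigcap_j\ker E_j(h,\cdot).\]
This subspace depends only on $h+V'$, so the sets $h+H_h$ partition $V$. It has
codimension at most $2s$ in $V'$, so $P$ has rank at least $\rho$ on it.

Call $h$ \emph{regular} if $B_P(h,\cdot)$ maps $H_h$ on to $\F_p^{R+r}$. By
considering each set $h+H_h$ in turn, we see that the proportion of irregular $h$
is at most $p^{R+r-\rho}\leq2^{-s-1}$. For $x_0\in V$ and $z\in\F_p^r$ let
\[D(h,x_0,z)=\frac{p^{R+r}}{|H_h|}\,
\bigl|\{x\in A_h\cap(x_0+H_h):q'(x+h)-q'(x)=z\}\bigr|.\]
If $h$ is regular, then this is the density of $A_h$ on the \emph{cell}
\[\{x\in x_0+H_h:P(x+h)-P(x)=(0,z)\}.\]
The cells partition $X_h$ into cosets of $H_h\cap\ker B_P(h,\cdot)$, which is a
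subspace of $Z_h$.

Now fix $h_0$ and $x_0$, write $H=H_{h_0}$ and $x_1=x_0+h_0$, and consider the two
sets
\[G_i=\{(y,q'(x_i+y)):y\in H,\ x_i+y\in A\}\subset H\times\F_p^r\qquad(i=0,1).\]
Take an affine subspace of $H\times\F_p^r$ of codimension $\kappa\leq K$. By Gaussian
elimination, we can define it by some equations that involve $H$ only and at most
$r$ others whose restrictions to $\F_p^r$ are linearly independent. So the set $Y$
of points $x_i+y$ such that $(y,q'(x_i+y))$ lies in this subspace is defined in $V$
by at most $k$ quadratic equations and at most $k\rho_1+2s+K$ linear ones. By
(\ref{atoms}), we have $|W\cap Y|\leq(1+c)p^{-R-\kappa}|H|$. If $C$ is large enough,
then the spreadness of $A$ tells us that $G_i$ has density at most
\[\beta=(1+c)^2\alpha p^{-R-r}\]
on the subspace. Since $\beta\geq2^{-t}$, Lemma \ref{sift} applies to $G_0$ and
$G_1$. The function $g$ in that lemma satisfies $D(h_0+u,x_0,z)=p^{R+2r}g(u,z)$
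for $u\in H$. Averaging over $h_0$ and $x_0$, we obtain
\begin{equation}\label{moment}
\E_h\E_{x_0,z}D(h,x_0,z)^t\leq\bigl((1+c)^5\alpha^2p^{-R}\bigr)^t.
\end{equation}

Suppose that $h$ is regular and that the conclusion fails for some coset of $Z_h$.
This coset meets $A_h$, so it lies in $X_h$. It is a union of cells and makes up a
proportion at least $p^{-2s}$ of $X_h$. By convexity,
\[\E_{x_0,z}D(h,x_0,z)^t\geq p^{-2s}\bigl((1+\delta)\alpha^2p^{-R}\bigr)^t.\]
By (\ref{moment}), the proportion of such $h$ is at most
$p^{2s}(1+c)^{-t}\leq2^{-s-1}$.
\end{proof}

Notice that we can make the exceptional set as small as we like by increasing $s$,
and that this has no effect on the number of quadratic equations. That is what will
allow us to take a union bound over our list.

\begin{proposition}\label{count}
For every $\eps\in(0,1/2)$ there exist $c>0$ and $C$ with the following property.
Let $Q:V\to\F_p^R$ have rank at least $(L+R)^C$, and let $A$ be a
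$(c,L^C,(L+R)^C)$-spread subset of $W=Q^{-1}(0)$ of density $\alpha\geq2^{-L}$ in
$W$. Then for every $w\in W$ we have
\[\Lambda_w(A)\geq(1-4\eps)\alpha^7\Lambda_w(W)\qquad\text{and}\qquad
\Lambda_w(W)\geq p^{-6R}/2.\]
\end{proposition}

\begin{proof}
Let $\delta_1$ and $C_1$ be given by Proposition \ref{relkm} for $\eps$, and set
\[k=(2L)^{C_1},\qquad\eps_1=\eps\delta_1/4,\qquad
\eta=\eps_1\alpha^3p^{-3R-k}/8.\]
We shall take $c\leq\eps_1$ sufficiently small and then $C$ sufficiently large. In
particular, by (\ref{atoms}), the density of $A$ in $V$ lies between
$(1-c)\alpha p^{-R}$ and $(1+c)\alpha p^{-R}$.

Fix $w\in W$. Let us call $h$ \emph{good} if $B_Q(h,\cdot)$ is surjective and $A_h$
has density at most $(1+\eps_1)\alpha^2p^{-R}$ on every affine subspace that has
codimension at most $k$ in a coset of $T_w\cap h^\perp$. We claim that all but a
proportion $3\eta$ of $h$ are good.

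Take the list given by Lemma \ref{list}, and let $J$ be its length. Then there is an
integer $s=(L+R)^{O_\eps(1)}$ with $s\geq L+R+k$ and $J^k2^{-s}\leq\eta$. For every
sequence $(q_1,\gamma_1),\dots,(q_k,\gamma_k)$ of members of the list, apply Lemma
\ref{cells} with $\delta=\eps_1/2$ and $T=T_w\cap\bigcap_j\ker\gamma_j$. Discard every
$h$ that is exceptional for one of these applications, or is exceptional in Lemma
\ref{list}, or is such that $B_Q(h,\cdot)$ is not surjective. Each of the three kinds
accounts for a proportion at most $\eta$ of $V$, the last because $Q$ has high rank.

Let $h$ be one of those that remain, and let $\Gamma_0$ be the annihilator of
$T_w\cap h^\perp$, which has dimension at most $2R$. An affine subspace of the kind we
are interested in has the form $x_0+\Gamma^\perp$, where $\Gamma\supset\Gamma_0$ and
$\dim(\Gamma/\Gamma_0)\leq k$. Let $\Gamma'$ be the span of $\Gamma_0$ and those
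$\xi\in\Gamma$ with $|\widehat{A_h}(\xi)|\geq\eta$. By (\ref{poisson}), the densities
of $A_h$ on $x_0+\Gamma^\perp$ and on $x_0+\Gamma'^\perp$ differ by at most
$p^{2R+k}\eta\leq\eps_1\alpha^2p^{-R}/2$. Moreover, $\Gamma'$ is spanned by $\Gamma_0$
and at most $k$ forms $B_{q_j}(h,\cdot)+\gamma_j$ that come from the list. Hence
$\Gamma'^\perp$ contains the subspace $Z_h$ from one of our applications of Lemma
\ref{cells}, and the density of $A_h$ on $x_0+\Gamma'^\perp$ is at most
$(1+\eps_1/2)\alpha^2p^{-R}$. So $h$ is good, as claimed.

We must also check that $A_h$ is usually not too small. Let
$d_h=p^{2R}\alpha^{-2}|A_h|/|V|$. If $h$ is good, then the density of $A_h$ in $X_h$ is
$d_h\alpha^2p^{-R}$, and $d_h\leq1+\eps_1$. By spreadness and (\ref{atoms}), the set $A$
itself satisfies the hypotheses of Proposition \ref{relkm} with $\eps_1$ in place of
$\eps$. The conclusion is that
\[\E_hA(w+h)\,|A_h|/|V|\geq(1-\eps_1)\alpha^3p^{-3R},\]
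and hence that $\E_{h\in A-w}d_h\geq1-2\eps_1$. Since $d_h\leq p^{2R}\alpha^{-2}$ for
every $h$, the $h$ that are not good contribute at most
$6\eta p^{3R}\alpha^{-3}\leq\eps_1$ to this average. So if $\theta$ is the proportion of
$h\in A-w$ that are good and satisfy $d_h\geq1-\delta_1$, then
\[1-3\eps_1\leq\theta(1+\eps_1)+(1-\theta)(1-\delta_1),\]
from which it follows that $\theta\geq1-4\eps_1/\delta_1=1-\eps$.

For each such $h$, both $w$ and $w+h$ lie in $W$, so $X_h=w+h^\perp$. The rank of $Q$
drops by at most $2R$ when we restrict it to $X_h$, and the subspace $T_w$ is replaced
by $T_w\cap h^\perp$. We may therefore apply Proposition \ref{relkm} to $A_h$ inside
$X_h$, with $\alpha^2$ and $2L$ in place of $\alpha$ and $L$. It gives
\[\E_{x,y\in h^\perp}A_h(w+x)A_h(w+y)A_h(w+x+y)\geq(1-\eps)\alpha^6p^{-3R}.\]
As $h^\perp$ has codimension $R$, substituting into (\ref{slice}) yields
\[\Lambda_w(A)\geq(1-c)\alpha p^{-R}\cdot\theta\cdot p^{-2R}(1-\eps)\alpha^6p^{-3R}
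\geq(1-\eps)^3\alpha^7p^{-6R}.\]

It remains to estimate $\Lambda_w(W)$. Since $Q(w)=0$, the seven points lie in $W$ if
and only if $Q(w+h_i)=0$ for each $i$ and $B_Q(h_i,h_j)=0$ for each $i<j$. By Lemma
\ref{indep}(i), $\Lambda_w(W)$ lies between $(1-\eps)p^{-6R}$ and $(1+\eps)p^{-6R}$, and
both conclusions follow.
\end{proof}

All that is left is to find a variety in which our set is spread.

\begin{theorem}\label{main}
For every prime $p$ and every $\eps\in(0,1)$ there exists $C$ with the following
property. Let $A\subset\F_p^n$ have density $\alpha>0$. Then there are an integer
$m\leq(\log_2(4/\alpha))^C$ and a non-empty quadratic variety $W$ of complexity at most
$m$ such that $A$ has density at least $\alpha$ in $W$ and
\[\Lambda_w(A\cap W)\geq(1-\eps)\alpha^7\Lambda_w(W)\geq\tfrac12(1-\eps)\alpha^7p^{-6m}\]
for every $w\in W$.
\end{theorem}

\begin{proof}
Let $L=\lceil\log_2(4/\alpha)\rceil$, and let $c$ and $C_0$ be given by Proposition
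\ref{count} for $\eps/4$. Set
\[k=L^{C_0},\qquad I=\lceil L/\log_2(1+c)\rceil,\qquad R_0=kI,\qquad
\rho=(L+R_0)^{C_0}.\]
We shall construct a sequence of non-empty varieties $W_i$, beginning with
$W_0=\F_p^n$. Each $W_i$ will be the zero set, in an affine subspace $V_i$, of a
quadratic map of rank at least $\rho$ with at most $ki$ coordinates, and $A$ will have
density at least $(1+c)^i\alpha$ in $W_i$. Since a density cannot exceed $1$, this last
property forces $i<I$.

If $A\cap W_i$ is $(c,k,\rho)$-spread in $W_i$, then we stop. Otherwise there is a set
$Y$, defined by at most $k$ quadratic equations and $\rho$ linear ones, such that the
density of $A$ in $W_i\cap Y$ is more than $1+c$ times its density in $W_i$. Apply Lemma
\ref{reduce} to $W_i\cap Y$, inside the affine subspace of $V_i$ defined by the linear
equations, and let $W_{i+1}$ be a part on which $A$ is densest. Then $V_{i+1}$ has
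codimension at most $(R_0+1)\rho$ in $V_i$.

The process stops at a variety $W=W_i$ of complexity at most
\[m=R_0+I(R_0+1)\rho=L^{O_\eps(1)}.\]
Now apply Proposition \ref{count} to $A\cap W$ inside $V_i$. Computing $\Lambda_w$ in
$\F_p^n$ rather than in $V_i$ multiplies both $\Lambda_w(A\cap W)$ and $\Lambda_w(W)$ by
$p^{-3\operatorname{codim}V_i}$, so the theorem follows.
\end{proof}

Taking $\eps=1/2$ and using (\ref{cube}), we obtain the statement of
\cite[Theorem 1.1]{CGGW}, for every prime and with a polylogarithmic bound.

\begin{corollary}\label{correct}
Let $A\subset\F_p^n$ have density $\alpha>0$. Then $A+A-A$ contains a non-empty quadratic
variety $W$ of complexity at most $(\log_2(4/\alpha))^{O_p(1)}$ with the following
property. For every $w\in W$ there exist $a_1,\dots,a_7\in A$ such that
\[q(w)=q(a_1)+q(a_2)+q(a_3)-q(a_4)-q(a_5)-q(a_6)+q(a_7)\]
for every polynomial $q:\F_p^n\to\F_p$ of degree at most $2$.
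\end{corollary}

\section{Concluding remarks}

It is observed in \cite{CGGW} that every point of $\F_2^n$ can be moved into a non-empty
variety of low complexity by changing a few coordinates. For general $p$, if $W$ has
complexity at most $m$ and $x\in\F_p^n$, then $v\mapsto W(x+v)$ is a non-zero polynomial
function of degree at most $2(p-1)m$. It remains non-zero when we set to zero all the
variables outside one of its monomials, so $x+v\in W$ for some $v$ with at most
$2(p-1)m$ non-zero coordinates. Thus, by Corollary \ref{correct}, the value of a
quadratic polynomial at an \emph{arbitrary} point is determined by seven of its values on
$A$ and the terms that involve one of polylogarithmically many variables. The results of
\cite{CGGW} are also algorithmic, and we have not tried to match that aspect of their
work.

We have made no attempt to optimize the exponent in Theorem \ref{main}. Proposition
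\ref{lower} leaves open the possibility that the complexity can be taken to be
$O(\log(1/\alpha))$. Our method cannot show this, if only because it relies on Theorem
\ref{ap}. Even for subspaces in iterated sumsets, a bound of that strength is the
polynomial Bogolyubov conjecture, which is discussed in \cite{HKL}.

Finally, one would expect a similar theorem for polynomials of any degree $d$, with cubes
of dimension $d+1$. The identity (\ref{slice}) generalizes in an obvious way, and
quasipolynomial inverse theorems are available in high characteristic \cite{Mil}. However,
we have relied heavily on the fact that a quadratic of low rank can be traded for linear
equations, whose number plays no further part in the argument. A cubic of low rank has to
be traded for quadratic equations, and one would need to prevent the number of these from
growing too quickly during the iteration. We have not been able to do this, and the
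question remains open when $d\geq3$.

\begin{thebibliography}{99}

\bibitem{BS} T. F. Bloom and O. Sisask, \emph{The Kelley--Meka bounds for sets free of
three-term arithmetic progressions}, Essent. Number Theory \textbf{2} (2023), 15--44.

\bibitem{CGGW} D. Castro-Silva, A. Golovnev, T. Gur and J. Wolf, \emph{A quadratic
Bogolyubov theorem and quantum worst-case to average-case reductions}, arXiv:2612.09000.

\bibitem{CS} E. Croot and O. Sisask, \emph{A probabilistic technique for finding
almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010), 1367--1396.

\bibitem{Fei} Y. Fei, \emph{Improved almost-periodicity bounds and the Bogolyubov--Ruzsa
lemma}, arXiv:2611.38354.

\bibitem{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct.
Anal. \textbf{11} (2001), 465--588.

\bibitem{GGMT1} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of
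Marton}, Ann. of Math. \textbf{201} (2025), 515--549.

\bibitem{GGMT2} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture
in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{GW1} W. T. Gowers and J. Wolf, \emph{The true complexity of a system of linear
equations}, Proc. London Math. Soc. \textbf{100} (2010), 155--176.

\bibitem{GW2} W. T. Gowers and J. Wolf, \emph{Linear forms and quadratic uniformity for
functions on $\F_p^n$}, Mathematika \textbf{57} (2011), 215--237.

\bibitem{GT1} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm},
Proc. Edinb. Math. Soc. \textbf{51} (2008), 73--153.

\bibitem{GT2} B. Green and T. Tao, \emph{New bounds for Szemer\'edi's theorem, Ia:
progressions of length 4 in finite field geometries revisited}, arXiv:1205.1330.

\bibitem{HKL} K. Hosseini, Z. Kelley and S. Lovett, \emph{Improvements and barriers on the
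Bogolyubov--Ruzsa theorem}, arXiv:2612.03344.

\bibitem{HL} K. Hosseini and S. Lovett, \emph{A bilinear Bogolyubov--Ruzsa lemma with
polylogarithmic bounds}, Discrete Anal. (2019), Paper No. 10.

\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th
IEEE FOCS (2023), 933--973; arXiv:2302.05537.

\bibitem{Mil} L. Mili\'cevi\'c, \emph{A quasipolynomial inverse theorem for the
$U^k(\F_p^n)$ norm in the high characteristic}, arXiv:2609.33733.

\bibitem{Pre} S. Prendiville, \emph{An inverse theorem for the Gowers $U^3$-norm relative
to quadratic level sets}, preprint, 2024.

\bibitem{Sam} A. Samorodnitsky, \emph{Low-degree tests at large distances}, Proc. 39th ACM
STOC (2007), 506--515.

\bibitem{San} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5}
(2012), 627--655.

\bibitem{SS} T. Schoen and O. Sisask, \emph{Roth's theorem for four variables and additive
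structures in sums of sparse sets}, Forum Math. Sigma \textbf{4} (2016), e5.

\bibitem{War} E. Warning, \emph{Bemerkung zur vorstehenden Arbeit von Herrn Chevalley},
Abh. Math. Sem. Univ. Hamburg \textbf{11} (1935), 76--83.

\end{thebibliography}

\end{document}
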